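\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{esint}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\del}{\delta}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}

\title[Homogenization of the viscous G-equation]
{Stochastic homogenization of the viscous G-equation in incompressible random flows}
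\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the viscous G-equation homogenizes, almost surely and locally uniformly, in every bounded, Lipschitz, stationary ergodic, steady incompressible flow whose mean is smaller than the laminar speed. The dimension, the intensity of the flow and the viscosity are arbitrary, and neither mixing nor a stationary stream function is assumed. We also determine the directions in which the flow speeds up the front. Homogenization holds, more generally, for convex Lipschitz Hamiltonians that are coercive up to an incompressible drift of mean zero. The main tool is a two-sided mean value inequality for subsolutions, which takes the place of gradient bounds.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the limit, as $\ep\to0$, of the viscous G-equation
\begin{equation}\label{e.G}
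\left\{
\begin{aligned}
&u^\ep_t-\ep d\,\Delta u^\ep+|Du^\ep|+V\left(\frac x\ep,\om\right)\cdot Du^\ep=0 &\quad&\text{in }\R^n\times(0,\infty),\\
&u^\ep=u_0 &&\text{on }\R^n\times\{0\}.
\end{aligned}
\right.
\end{equation}
Here $d>0$ is a constant, $u_0$ is uniformly continuous, and $V$ is a bounded, Lipschitz, divergence free, stationary ergodic vector field on a probability space $(\Om,\cF,\bP)$. We require that $|\E V|<1$, which includes all flows of mean zero. The amplitude of $V$ is not restricted, so the Hamiltonian $|p|+V\cdot p$ is in general not coercive.

We show that there is a deterministic, convex and positively homogeneous $\ol H:\R^n\to\R$ such that, with probability one, $u^\ep$ converges locally uniformly to the viscosity solution of
\begin{equation}\label{e.hom}
\left\{
\begin{aligned}
&\ol u_t+\ol H(D\ol u)=0&\quad&\text{in }\R^n\times(0,\infty),\\
&\ol u=u_0&&\text{on }\R^n\times\{0\}.
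\end{aligned}
\right.
\end{equation}
In particular, for $\ep=1$ and planar data $u_0(x)=p\cdot x$, the ratio $-u^1(0,t,\om)/t$ converges almost surely to $\ol H(p)$ as $t\to\infty$.

The G-equation is a standard model for thin premixed flames carried by a fluid, and $\ol H(p)$ is the turbulent flame speed in the unit direction $p$. The Laplacian represents heat diffusion along the front, or the viscosity of a numerical scheme; see the survey of Xin, Yu and Ronney \cite{XYR}. Its effect on the speed can be large. In periodic flows, where the speed is given by a cell problem, Nolen, Xin and Yu \cite{NXY} and Liu, Xin and Yu \cite{LXY} showed that viscosity can change the law by which the speed grows with the intensity of the flow. To our knowledge, the existence of the speed in general random flows was open, even for $n=2$.

Much more is known when $d=0$. Periodic homogenization was proved by Cardaliaguet, Nolen and Souganidis \cite{CNS} and by Xin and Yu \cite{XY}. Nolen and Novikov \cite{NN} treated planar random flows under a condition on the stream function. Cardaliaguet and Souganidis \cite{CS} then handled stationary ergodic flows in all dimensions, through a controllability estimate for fields of mean zero, and characterized the enhancement of the speed. Further controllability estimates are due to Burago, Ivanov and Novikov \cite{BIN1} and Feldman \cite{F}. Under finite range of dependence, unsteady flows were treated in \cite{BIN2}, and Cooperman \cite{Co} obtained rates for flows that need not be incompressible. These works rely on reachable sets or, equivalently, on the fact that each level set evolves independently of the others. Viscosity destroys this structure.

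Viscous Hamilton-Jacobi equations with convex superlinear Hamiltonians were homogenized by Lions and Souganidis \cite{LS} and by Kosygina, Rezakhanlou and Varadhan \cite{KRV}. Armstrong and Souganidis \cite{AS1,AS2} introduced the metric problem and the reversed perturbed test function argument, which Armstrong and Tran \cite{AT} developed further. Armstrong and Cardaliaguet \cite{AC} covered some Hamiltonians of linear growth, assuming finite range of dependence and a condition that gives Lipschitz bounds. None of these results applies to \eqref{e.G} when $V$ is large. Moreover, homogenization of a first order equation need not survive the addition of viscosity, as Jin \cite{Jin} recently showed for quasiconvex Hamiltonians.

Our starting point is an idea of Jing, Souganidis and Tran \cite{JST}, who studied superquadratic equations in dynamic environments. They observed that gradient bounds can be dispensed with. If a subadditive fundamental solution has a modulus of continuity \emph{at the macroscopic scale}, then its limit is uniform with respect to the vertex, and the reversed test function argument identifies the limit of the approximate cell problem. In \cite{JST} the modulus is supplied by the H\"older estimates of \cite{CC,CSi}, which need superquadratic growth. We follow the same plan, but must find a different source of continuity.

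That source is a deterministic estimate. Suppose that $W$ is bounded and divergence free, and that $-\Delta z+W\cdot Dz+|Dz|\le0$ in a large ball $B_R$. We prove that, for every $c\in\R$,
\begin{equation}\label{e.mvi}
c-C\fint_{B_R}|z-c|\ \le\ \sup_{B_{r_0}}z\ \le\ \sup_{B_{R/2}}z\ \le\ c+C\fint_{B_R}|z-c|,
\end{equation}
where $r_0$ and $C$ depend only on the dimension and on $\|W\|_{L^\infty}$. The last inequality follows from De Giorgi's iteration. The first one is the main point: a subsolution cannot have a deep well that is narrow compared with $R$ and wide compared with the viscous scale. Without viscosity one would apply the isoperimetric inequality to sublevel sets, as in \cite{CNS}. With viscosity, $\min\{z,k\}$ is not a subsolution. We show that at scale $r$ it nevertheless behaves like one, if the level is moved by $(\log r)^{-2}$ times the oscillation. These losses are summable over geometric scales.

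From \eqref{e.mvi} we obtain a Lipschitz estimate above a random scale, about which we know only that it grows sublinearly in space. This gives a subadditive metric $m_\mu$ for each admissible level $\mu$. Its large scale limit is the support function of a convex set, and these sets determine $\ol H$. We do not address flows with $|\E V|\ge1$, unsteady flows, or degenerate diffusions.

Section \ref{s.results} contains the hypotheses and the main statements. In Section \ref{s.mvi} we prove \eqref{e.mvi}. Section \ref{s.metric} establishes the large scale Lipschitz estimate and the limit of the metric. The approximate cell problem and the initial value problem are treated in Section \ref{s.cell}. In Section \ref{s.formula} we give a formula for $\ol H$ and characterize enhancement.

\subsection*{Notations}
We write $B_r(x)$ for the open ball, $B_r=B_r(0)$, $|S|$ for the Lebesgue measure of $S$, and $\fint_S$ for the average over $S$. In each dimension we fix a smooth even probability density $\psi$ that is positive in $B_1$ and zero elsewhere. For a kernel $\Psi$ on $\R^N$, we set $\Psi_\ell=\ell^{-N}\Psi(\cdot/\ell)$. Constants denoted by $C$ depend only on the dimension and on the structural constant $\Lambda$, and $C_p$ may also depend on $p$. The variable $\om$ is often omitted.

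\section{Assumptions, the metric, and the main results}\label{s.results}

\subsection{The setting and the assumptions}
Let $(\tau_x)_{x\in\R^n}$ be a jointly measurable, measure preserving and ergodic action of $\R^n$ on $(\Om,\cF,\bP)$. Random variables are allowed to be measurable for the completion of $\cF$. A field $f$ is stationary if $f(x+y,\om)=f(x,\tau_y\om)$. We study
\begin{equation}\label{e.gen}
u^\ep_t-\ep\Div\left(A\left(\frac x\ep,\om\right)Du^\ep\right)+H\left(Du^\ep,\frac x\ep,\om\right)=0\quad\text{in }\R^n\times(0,\infty),\qquad u^\ep(\cdot,0)=u_0.
\end{equation}
For some $\Lambda\ge1$ and all $\om$, we assume that
\begin{enumerate}
\item[(A1)] $A$ and $H$ are measurable, and stationary in $x$;
\item[(A2)] $A$ is symmetric, $\Lambda^{-1}Id\le A\le\Lambda\, Id$ and $\|A(\cdot,\om)\|_{C^{1,1}}\le\Lambda$;
\item[(A3)] $H$ is convex in $p$, $|H(0,x,\om)|\le\Lambda$, and
\[
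|H(p,x,\om)-H(p',y,\om)|\le\Lambda\big(|p-p'|+(1+|p|)|x-y|\big);
\]
\item[(A4)] there is a measurable stationary vector field $b$, with $|b|\le\Lambda$, $\E b=0$ and $\Div b=0$ in the sense of distributions, such that
\[
H(p,x,\om)\ge\Lambda^{-1}|p|+b(x,\om)\cdot p-\Lambda .
\]
\end{enumerate}
We refer to (A1)--(A4) together as (A). Equation \eqref{e.G} satisfies (A) with $b=V-\E V$ and $\Lambda$ large, since $|p|+V\cdot p\ge(1-|\E V|)|p|+b\cdot p$. Variable and anisotropic laminar speeds are covered as well.

Set
\[
\cN[w]:=-\Div(A(x,\om)Dw)+H(Dw,x,\om).
\]
For $C^2$ functions we have the pointwise bound
\begin{equation}\label{e.pert}
\big|\cN[w+\varphi]-\cN[w]\big|\le C\big(|D\varphi|+|D^2\varphi|\big).
\end{equation}
By (A3), $H(Dw,x)-H(Dw',x)$ is the product of $D(w-w')$ with a vector field bounded by $\Lambda$. The classical theory of uniformly elliptic equations \cite[Chapters 6, 8, 9 and 11]{GT} therefore gives the comparison principle in balls, interior $C^{2,\alpha}$ estimates, and the following standard facts. Subsolutions belong to $C\cap H^1_{\rm loc}$ and are understood in the weak sense.
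\begin{enumerate}
\item[(F1)] The maximum of two subsolutions of $\cN[w]=\mu$ is a subsolution. If $w$ is a subsolution in $\R^n$ and $B$ is a ball, the Dirichlet problem in $B$ with data $w$ has a solution in $C^2(B)\cap C(\ol B)\cap H^1(B)$. Replacing $w$ in $B$ by this solution gives a subsolution that lies above $w$, called the lift of $w$ in $B$.
\item[(F2)] For $\del\in(0,1]$ and $p\in\R^n$, the approximate cell problem
\begin{equation}\label{e.cell}
\del v^\del+\cN[p\cdot x+v^\del]=0\quad\text{in }\R^n
\end{equation}
has a unique bounded solution $v^\del(\cdot,\om;p)\in C^2(\R^n)$. It is stationary, continuous in $\del$ and concave in $p$, and its first and second derivatives have deterministic bounds depending on $\del$ and $p$. Moreover, $|\del v^\del|\le C(1+|p|)$ and $\del|v^\del(\cdot;p)-v^\del(\cdot;p')|\le C|p-p'|$.
\end{enumerate}
For uniformly continuous $u_0$, problem \eqref{e.gen} has a unique viscosity solution of at most linear growth. The same is true of \eqref{e.hom} when $\ol H$ is Lipschitz, and both problems satisfy the comparison principle in this class.

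\subsection{Subsolutions and the metric}
For $\mu\in\R$, let
\[
\cS_\mu(\om):=\Big\{w\in C(\R^n)\cap H^1_{\rm loc}(\R^n)\,:\,\cN[w]\le\mu\text{ in }\R^n,\ \ \sup_x\frac{|w(x)|}{1+|x|}<\infty\Big\}.
\]
Given a constant $L\ge1$, we write $L_\mu=L(1+|\mu|)$ and associate to $w\in\cS_\mu$ the envelope
\[
\widehat w(x):=\sup_{x'\in\R^n}\big(w(x')-L_\mu|x-x'|\big).
\]
If it is finite, it is $L_\mu$-Lipschitz. The next theorem says that it stays close to $w$.

\begin{theorem}\label{t.reg}
Assume {\upshape(A)}. There are constants $L,r_0\ge1$, depending only on $n$ and $\Lambda$, a stationary field $r_*\ge2r_0$, and an invariant event $\Om_0$ of full probability on which
\begin{equation}\label{e.sublin}
\lim_{R\to\infty}\frac1R\sup_{B_R}r_*(\cdot,\om)=0
\end{equation}
and the following holds for all $\mu\in\R$, $w\in\cS_\mu(\om)$ and $x\in\R^n$.

\noindent{\upshape(i)} $\widehat w(x)\le\sup_{B_{r_0}(x)}w+L_\mu r_*(x)$.

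\noindent{\upshape(ii)} If $w$ is $C^2$ and $\cN[w]\ge-|\mu|$ in $B_{5r_0}(x)$, then $0\le\widehat w(x)-w(x)\le CL_\mu r_*(x)$.
\end{theorem}

The set of pairs $(\om,w)$ with $w\in\cS_\mu(\om)$ is measurable in the product of $\Om$ with the Polish space $C(\R^n)\cap H^1_{\rm loc}(\R^n)$, because countably many test functions suffice. By the measurable projection theorem, the supremum over $\cS_\mu(\om)$ of a Borel function of $w$ is a random variable. In particular, so is
\[
\mu_*:=\inf\{\mu:\cS_\mu(\om)\ne\emptyset\}\in[-\infty,\Lambda].
\]
It is translation invariant, so, after shrinking $\Om_0$, it is constant on $\Om_0$. For $\om\in\Om_0$ and $\mu$ in $\mathcal M:=\Q\cap(\mu_*,\infty)$, we define the metric
\begin{equation}\label{e.m}
m_\mu(x,y,\om):=\sup_{w\in\cS_\mu(\om)}\big(\widehat w(x)-\widehat w(y)\big).
\end{equation}
This is a variant of the maximal subsolution of \cite{AT}, and it plays the role of the fundamental solution of \cite{JST}. We use envelopes because we have no moment bound on $r_*$. Already for $d=0$ the natural passage times may fail to be integrable; see the example in \cite{CS}.

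\subsection{Main theorems}
We begin with the large scale limit of the metric.

\begin{theorem}\label{t.shape}
Assume {\upshape(A)}. There are an event $\Om_1\subseteq\Om_0$ of full probability and convex, positively homogeneous functions $\ol m_\mu:\R^n\to\R$, nondecreasing in $\mu\in\mathcal M$, such that, for all $\om\in\Om_1$, $\mu\in\mathcal M$ and $R>0$,
\begin{equation}\label{e.shape}
\lim_{\rho\to\infty}\ \sup_{x,y\in B_R}\left|\frac1\rho m_\mu(\rho x,\rho y,\om)-\ol m_\mu(x-y)\right|=0.
\end{equation}
\end{theorem}

Thus $\ol m_\mu$ is the support function of the nonempty compact convex set
\[
\cK_\mu:=\{p\in\R^n: p\cdot x\le\ol m_\mu(x)\text{ for all }x\in\R^n\}.
\]
The effective Hamiltonian is
\begin{equation}\label{e.Hbar}
\ol H(p):=\inf\{\mu\in\mathcal M:p\in\cK_\mu\}.
\end{equation}

\begin{theorem}\label{t.hom}
Assume {\upshape(A)}. Then $\ol H$ is finite, convex and Lipschitz. There is an event $\widetilde\Om$ of full probability such that, for every $\om\in\widetilde\Om$ and every uniformly continuous $u_0$, the solution $u^\ep$ of \eqref{e.gen} converges, locally uniformly in $\R^n\times[0,\infty)$ as $\ep\to0$, to the solution $\ol u$ of \eqref{e.hom}.
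\end{theorem}

This is deduced from the corresponding statement for \eqref{e.cell}, which holds on the same event.

\begin{theorem}\label{t.cell}
Assume {\upshape(A)}. There is an event $\widetilde\Om\subseteq\Om_1$ of full probability such that, for all $\om\in\widetilde\Om$, $p\in\R^n$ and $R>0$,
\begin{equation}\label{e.celllim}
\lim_{\del\to0}\ \sup_{B_{R/\del}}\big|\del v^\del(\cdot,\om;p)+\ol H(p)\big|=0.
\end{equation}
\end{theorem}

\section{The mean value inequality}\label{s.mvi}

This section is deterministic, and we work in $\R^N$ with $N\ge2$. Fix $\Lambda\ge1$. For a ball $B$ and $\nu>0$, let $\cZ_\nu(B)$ be the set of $z\in C(B)\cap H^1_{\rm loc}(B)$ that satisfy
\begin{equation}\label{e.Z}
-\Div(ADz)+W\cdot Dz+|Dz|\le0\quad\text{weakly in }B
\end{equation}
for some Lipschitz symmetric matrix field $A$ and some measurable vector field $W$ with
\[
0\le A\le\Lambda\nu\, Id,\qquad|\Div A|\le\Lambda,\qquad|W|\le\Lambda,\qquad\Div W=0.
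\]
The class is preserved by adding constants, by multiplying by positive numbers, and by $z\mapsto\max\{z,k\}$. For the last property, multiply the test function by $\min\{(z-k)_+/t,1\}$, use $A\ge0$, and let $t\downarrow0$. If $z\in\cZ_\nu(B_{rR})$, then $z(r\,\cdot)\in\cZ_{\nu/r}(B_R)$.

\begin{theorem}\label{t.mvi}
There are $r_0\ge1$ and $C$, depending only on $N$ and $\Lambda$, such that \eqref{e.mvi} holds for all $R\ge2r_0$, $z\in\cZ_1(B_R)$ and $c\in\R$.
\end{theorem}

\subsection{The upper bound}
If $z\in\cZ_\nu(B)$ and $\zeta\in C^2_c(B)$ are nonnegative, integration by parts in \eqref{e.Z} gives
\begin{equation}\label{e.cacc}
\int\zeta|Dz|\le\int z\big(W\cdot D\zeta+\Div(AD\zeta)\big)\le C\int z\big(|D\zeta|+\nu|D^2\zeta|\big).
\end{equation}

\begin{lemma}\label{l.DG}
If $r\ge\nu$, $z\in\cZ_\nu(B_{2r})$ and $k\in\R$, then $\sup_{B_r}(z-k)_+\le C\fint_{B_{2r}}(z-k)_+$.
\end{lemma}

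\begin{proof}
We may take $r=1$, $\nu\le1$ and $k=0$. For $h>0$, set $k_j=h(1-2^{-j})$, $B^j=B_{1+2^{-j}}$ and $I_j=\int_{B^j}(z-k_j)_+$. By \eqref{e.cacc} and the Sobolev and Chebyshev inequalities,
\[
\|(z-k_{j+1})_+\|_{L^{N/(N-1)}(B^{j+1})}\le C4^jI_j,\qquad|\{z>k_{j+1}\}\cap B^j|\le2^{j+1}I_j/h.
\]
H\"older's inequality gives $I_{j+1}\le C8^jh^{-1/N}I_j^{1+1/N}$. Hence $I_j\to0$ if $h$ exceeds a large constant times $I_0$, and then $z\le h$ in $B_1$.
\end{proof}

\subsection{Almost one-dimensional subsolutions}
We next show that, where $\log z$ is close to a monotone function of one variable, every nondecreasing function of it satisfies an averaged inviscid inequality. The reason is that the flux of $W$ through parallel hyperplanes varies in a Lipschitz way. The lemma can be seen as a quantitative form of the chain rule for Anzellotti's pairing \cite{Anz}. What matters below is that the error is polynomial in the range $J$ of $\log z$. We set $q:=5N+2$.

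\begin{lemma}\label{l.flat}
Let $J$ be an integer, large enough in terms of $N$ and $\Lambda$, and let $\nu\le J^{-5}$. Suppose that $z\in\cZ_\nu(B_3)$ and $e^{-J}\le z\le1$, and put $f=\log z$. Let $\xi$ be a unit vector, let $g:\R\to[-J,0]$ be nondecreasing and Lipschitz, and set
\[
E:=\int_{B_3}\big(|f(x)-g(\xi\cdot x)|+\nu|Df(x)|\big)\,dx.
\]
Then, for every nondecreasing $1$-Lipschitz function $\Gamma:\R\to\R$,
\begin{equation}\label{e.flat}
\int\psi\,W\cdot D\Gamma(f)+\left|\int\psi\,D\Gamma(f)\right|\le J^{-2}\osc g+CJ^qE.
\end{equation}
\end{lemma}

\begin{proof}
{\itshape Step 1: The flux.} Choose coordinates with $\xi\cdot x=x_N$, and regard functions of $x_N$ as functions of $x$. Put $U=W+\xi$ and
\[
\Phi(t):=-\int_{\{x_N>t\}}U\cdot D\psi\,dx.
\]
Since $U$ is bounded and divergence free, $\Phi$ is $C$-Lipschitz and vanishes outside $(-1,1)$, and every Lipschitz $\Theta:\R\to\R$ satisfies
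\begin{equation}\label{e.flux}
\int\psi\,U\cdot D[\Theta(x_N)]\,dx=-\int\Theta(x_N)\,U\cdot D\psi\,dx=\int_\R\Phi\,\Theta'\,dt.
\end{equation}
Integrating by parts, we see that the left side of \eqref{e.flat} changes by at most $CE$ if $f$ is replaced by $g$. Since $\int\psi\,D\Gamma(g)$ is a nonnegative multiple of $\xi$, the resulting expression equals $\int\Phi\,(\Gamma\circ g)'\,dt$. As $0\le(\Gamma\circ g)'\le g'$, it suffices to show that
\begin{equation}\label{e.goal}
\int_{\{\Phi>J^{-2}\}}g'\,dt\le CJ^qE.
\end{equation}
The left side is at most $J$, so we may assume that $E\le J^{1-q}=J^{-5N-1}$.

Let $h=J^{-3}$ and $\rho=J^{-4}$, and fix $t_0$ with $\Phi(t_0)>J^{-2}$. For $J$ large,
\begin{equation}\label{e.Phipos}
\Phi\ge\tfrac12J^{-2}\quad\text{on }[t_0-2h,t_0+6h].
\end{equation}
Split $[t_0+h,t_0+5h]$ into $J$ intervals of length $4\rho$. On one of them, say $[t_1,t_1+4\rho]$, the function $g$ increases by at most $1$. With $k:=g(t_1)$, we then have $g\le k+1$ on $(-\infty,t_1+4\rho]$.

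\medskip
{\itshape Step 2: A pointwise bound.} For $0\le j\le J$, let
\[
S_j:=\{x:\ |x|\le1+2jJ^{-5},\ x_N\le t_1+\rho+2jJ^{-5}\},\qquad a_j:=\sup_{S_j}(z-e^{k+2})_+.
\]
On $S_J\cap\{z>e^{k+2}\}$ we have $f-g\ge1$, so this set has measure at most $E$. Lemma \ref{l.DG}, used with $r=J^{-5}$ around each point of $S_j$, gives
\[
a_j\le CJ^{5N}E\,a_{j+1}\le e^{-1}a_{j+1}\qquad(0\le j<J).
\]
Since $a_J\le1$, we get $a_0\le e^{-J}\le e^k$. Therefore $f\le k+3$ on $S_0$, and
\begin{equation}\label{e.S0}
|z-e^g|\le Ce^k|f-g|\quad\text{and}\quad|Dz|\le Ce^k|Df|\qquad\text{on }S_0.
\end{equation}

\medskip
{\itshape Step 3: The profile is almost constant near $t_0$.} Let $\eta$ be the continuous piecewise linear function that equals $1$ on $[t_0-h,t_1]$ and $0$ outside $[t_0-h-\rho,t_1+\rho]$. Then $\eta(x_N)\psi(x)$ is supported in $S_0$ and its gradient is bounded by $C/\rho$. We use it as a test function in \eqref{e.Z}. Since $\xi\cdot Dz\le|Dz|$, \eqref{e.S0} gives
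\[
\int\eta\psi\,U\cdot Dz\le\frac{C\nu}\rho\int_{S_0}|Dz|\le\frac C\rho e^kE,
\qquad
\left|\int\eta\psi\,U\cdot D(z-e^g)\right|\le\frac C\rho\int_{S_0}|z-e^g|\le\frac C\rho e^kE.
\]
Now use \eqref{e.flux} with $\Theta'=\eta\,(e^g)'$, together with \eqref{e.Phipos}, to find
\[
\tfrac12J^{-2}\big(e^k-e^{g(t_0-h)}\big)\le\int\Phi\,\eta\,(e^g)'\,dt\le CJ^4e^kE.
\]
Thus $1-e^{g(t_0-h)-k}\le CJ^6E\le1/2$, and so
\[
g(t_0+h)-g(t_0-h)\le k-g(t_0-h)\le CJ^6E.
\]
The set $\{\Phi>J^{-2}\}\subseteq(-1,1)$ is covered by at most $3J^3$ intervals $[t_0-h,t_0+h]$ with centers in the set. Since $q\ge9$, this proves \eqref{e.goal}.
\end{proof}

The profiles $g$ are supplied by the following elementary lemma.

\begin{lemma}\label{l.profile}
Let $F\in C^1(\ol B_5)$ take values in $[-J,0]$, let $|\xi|=1$, and set
\[
P=\int_{B_5}|DF|,\qquad X=\int_{B_5}\big(|DF|-\xi\cdot DF\big).
\]
There is a nondecreasing Lipschitz function $g:\R\to[-J,0]$ such that $\osc g\le CP$ and $\int_{B_3}|F(x)-g(\xi\cdot x)|\,dx\le C\sqrt{PX}$.
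\end{lemma}

\begin{proof}
Write $x=(x',x_N)$ with $x_N=\xi\cdot x$. The identity $\big|DF-|DF|\xi\big|^2=2|DF|(|DF|-\xi\cdot DF)$ and the Cauchy--Schwarz inequality show that $\int_{B_5}|D_{x'}F|$ and $\int_{B_5}(\partial_NF)_-$ are at most $\sqrt{2PX}$. The cylinder $Z=\{|x'|<3,\ |x_N|<3\}$ lies between $B_3$ and $B_5$. For $|t|\le3$, let $\ol F(t)$ be the mean of $F(\cdot,t)$ over $\{|x'|<3\}$, and let $g(t)=\max_{[-3,t]}\ol F$. Extend $g$ by constants. Then $\osc g\le CP$ and
\[
0\le g-\ol F\le\int_{-3}^3(\ol F')_-\le C\sqrt{PX}\quad\text{on }[-3,3].
\]
Poincar\'e's inequality on each slice gives $\int_Z|F-\ol F|\le C\sqrt{PX}$.
\end{proof}

\subsection{The decay of sublevel sets}
To use these lemmas we need a scale at which $\log z$ is, on average, almost one-dimensional. We find it by the pigeonhole principle of quantitative differentiation, for which see, for example, \cite{CKN}. The number of scales we need is a power of $J$, while the number available is of order $|\log\nu|$.

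\begin{proposition}\label{p.decay}
There are $\theta,\nu_0\in(0,1/2)$, depending only on $N$ and $\Lambda$, with the following property. If $\nu\le\nu_0$, $z\in\cZ_\nu(B_4)$ and $z\le1$, then
\[
\big|\{z\le|\log\nu|^{-2}\}\cap B_4\big|\le\theta|B_4|\quad\text{implies}\quad\big|\{z\le0\}\cap B_1\big|\le\theta|B_1|.
\]
\end{proposition}

\begin{proof}
Let $J$ be the least integer with $e^{1-J}\le|\log\nu|^{-2}$. Then $J$ is as large as we wish if $\nu_0$ is small, and
\begin{equation}\label{e.nuJ}
|\log\nu|\ge e^{(J-2)/2}.
\end{equation}
Put $\tilde z=\max\{z,e^{-J}\}$ and $f=\log\tilde z$. By \eqref{e.cacc},
\begin{equation}\label{e.crude}
\int_{B_3}|Df|\le e^J\int_{B_3}|D\tilde z|\le Ce^J.
\end{equation}
Fix $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Let $\Psi=\psi*\psi_5$; this kernel is bounded below by a positive constant on $B_5$. All convolutions below are at scales at most $e^{-2J}$ and involve only values in $B_3$. Such a convolution changes $\zeta$ by at most $Ce^{-2J}$.

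\medskip
{\itshape Step 1: The choice of a scale.} For $i\ge1$, set
\[
\ell_i=e^{-2Ji},\qquad\beta_i=1+\int\zeta\,|\Psi_{\ell_i}*Df|,\qquad\gamma=J^{-2q-4}.
\]
By \eqref{e.crude}, $1\le\beta_i\le e^{2J}$. Since $(1+\gamma)^{J^{2q+6}}\ge e^{J^2/2}>e^{2J}$, there is $i\le J^{2q+6}$ with $\beta_{i+1}\le(1+\gamma)\beta_i$. Write
\[
\beta=\beta_i,\qquad\ell=\ell_i,\qquad s=\ell_{i+1}=e^{-2J}\ell,\qquad F=\Psi_s*f.
\]
For $J$ large, \eqref{e.nuJ} gives $\nu\le s$. Define the nonnegative functions
\[
P=\Psi_\ell*|DF|,\qquad X=P-|\Psi_\ell*DF|,\qquad Y(y)=\frac1\ell\fint_{B_{3\ell}(y)}\big(|f-F|+\nu|Df|\big).
\]
Moving the convolution onto $\zeta$ and using \eqref{e.crude}, we get $\int\zeta P\le\beta_{i+1}-1+Ce^{-J}$. Since $\|\Psi_\ell*\Psi_s-\Psi_\ell\|_{L^1}\le Cs/\ell$, we also have $\int\zeta|\Psi_\ell*DF|\ge\beta-1-Ce^{-J}$. Finally, $\|f-F\|_{L^1(B_{5/2})}\le Cse^J$. Hence, for $J$ large,
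\begin{equation}\label{e.PXY}
\int\zeta P\le2\beta,\qquad\int\zeta X\le2\gamma\beta,\qquad\int\zeta Y\le Ce^{-J}.
\end{equation}

\medskip
{\itshape Step 2: A Caccioppoli inequality for all truncations.} Let $\Gamma$ be nondecreasing and $1$-Lipschitz. Given $y\in B_2$, choose a unit vector $\xi$ with $\xi\cdot(\Psi_\ell*DF)(y)=|(\Psi_\ell*DF)(y)|$. For the function $F(y+\ell\,\cdot)$, the two integrals in Lemma \ref{l.profile} are at most $C\ell P(y)$ and $C\ell X(y)$. We use the resulting profile in Lemma \ref{l.flat}, applied to $\tilde z(y+\ell\,\cdot)\in\cZ_{\nu/\ell}(B_3)$. This is allowed because $\nu/\ell\le e^{-2J}$, and the error there satisfies $E\le C\ell(\sqrt{PX}+Y)(y)$. After dividing \eqref{e.flat} by $\ell$, we obtain
\[
\psi_\ell*\big(W\cdot D\Gamma(f)\big)+|\psi_\ell*D\Gamma(f)|\le CJ^{-2}P+CJ^q\big(\sqrt{PX}+Y\big)\quad\text{in }B_2.
\]
We integrate this against $\zeta$. The first term gives $-\int\Gamma(f)\,W\cdot D(\psi_\ell*\zeta)$. On the right we use \eqref{e.PXY}, the Cauchy--Schwarz inequality and $J^q\sqrt\gamma=J^{-2}$. The result is
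\begin{equation}\label{e.coarse}
\int\zeta\,|\psi_\ell*D\Gamma(f)|\le C\int_{B_3}|\Gamma(f)|+CJ^{-2}\beta.
\end{equation}
Since $\Psi_\ell=\psi_{5\ell}*\psi_\ell$, moving $\psi_{5\ell}$ onto $\zeta$ shows that $\beta\le2+\int\zeta|\psi_\ell*Df|$. So \eqref{e.coarse} with $\Gamma(t)=t$ gives $\beta\le CJ+CJ^{-2}\beta$, and therefore $\beta\le CJ$. The last term in \eqref{e.coarse} is thus at most $C/J$.

\medskip
{\itshape Step 3: Conclusion.} Take $\Gamma(t)=\min\{t+J-1,0\}$ and $\chi=-\Gamma(f)$. Then $0\le\chi\le1$, $\chi=1$ where $z\le0$, and $\chi=0$ where $z\ge e^{1-J}$. The hypothesis gives $\int_{B_3}\chi\le C\theta$. By \eqref{e.coarse} and the Sobolev inequality for $\zeta\,(\psi_\ell*\chi)$,
\[
\|\psi_\ell*\chi\|_{L^{N/(N-1)}(B_1)}\le C(\theta+J^{-1}).
\]
By \eqref{e.crude}, $\|\chi-\psi_\ell*\chi\|_{L^1(B_1)}\le Ce^{-J}$. At a point where $\chi=1$, one of $\psi_\ell*\chi$ and $\chi-\psi_\ell*\chi$ is at least $1/2$. Consequently,
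\[
|\{z\le0\}\cap B_1|\le C(\theta+J^{-1})^{N/(N-1)}+Ce^{-J}.
\]
This is at most $\theta|B_1|$ if we choose first $\theta$ and then $\nu_0$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.mvi}]
The last inequality in \eqref{e.mvi} follows from Lemma \ref{l.DG}, and the middle one is trivial. For the first, we may assume that $c=0$ and $0<\fint_{B_R}|z|<\infty$. Divide $z$ by a large constant times this average. By Lemma \ref{l.DG} and Chebyshev's inequality, we then have
\[
z\le1\ \text{ in }B_{R/2}\qquad\text{and}\qquad|\{z\le-1\}\cap B_{R/2}|\le\theta|B_{R/2}|.
\]
It suffices to prove that $\sup_{B_{r_0}}z\ge-2$. Choose $r_0\ge4/\nu_0$ so large that
\[
\sum_{l\ge0}\big(\log(r_0/4)+l\log4\big)^{-2}\le\tfrac13.
\]
Let $R_j=4^{-j}R/2$, and let $j_*$ be the first index with $R_{j_*}\le r_0$, so that $R_{j_*}>r_0/4$. The levels
\[
k_j=-1-3\sum_{i=1}^j(\log R_i)^{-2},\qquad0\le j\le j_*,
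\]
are at least $-2$. We claim that $|\{z\le k_j\}\cap B_{R_j}|\le\theta|B_{R_j}|$ for $0\le j\le j_*$. This holds for $j=0$. To pass from $j-1$ to $j$, apply Proposition \ref{p.decay}, with $\nu=1/R_j$, to $\frac13(z(R_j\,\cdot)-k_j)$. Since $\theta<1$, the case $j=j_*$ gives a point of $B_{r_0}$ at which $z>-2$.
\end{proof}

\section{The large scale behavior of the metric}\label{s.metric}

\subsection{The Lipschitz estimate}
We return to the random setting. The field $r_*$ will be the scale above which the local averages of $b$ are small. Scales of this kind govern controllability in the inviscid problem \cite{BIN1,F}, and they are analogous to the minimal radius in the large scale regularity theory of elliptic equations \cite{ASm,GNO}.

\begin{proof}[Proof of Theorem \ref{t.reg}]
{\itshape Step 1: Removing the right side.} Let $w\in\cS_\mu$ and $K=\Lambda+|\mu|$. By (A4),
\begin{equation}\label{e.wsub}
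-\Div(ADw)+b\cdot Dw+\Lambda^{-1}|Dw|\le K.
\end{equation}
The function $z(x,s)=w(x)-\Lambda Ks$ satisfies $|Dz|\le|Dw|+\Lambda K$. It therefore satisfies \eqref{e.Z} in $\R^{n+1}$, with the matrix $\Lambda A\oplus0$ and the field $W=(\Lambda b,2)$. Theorem \ref{t.mvi}, with a larger structural constant, provides $r_0=r_0(n,\Lambda)$ such that, for all $x\in\R^n$, $R\ge2r_0$ and $c\in\R$,
\begin{equation}\label{e.mviw}
\sup_{B_{R/2}(x)}w\le\sup_{B_{r_0}(x)}w+C\fint_{B_R(x)}|w-c|+CKR.
\end{equation}

\medskip
{\itshape Step 2: The random scale.} For a small $\kappa=\kappa(n,\Lambda)>0$, fixed in Step 3, define
\[
r_*(x,\om):=\inf\Big\{R\ge2r_0+\kappa^{-1}:\ \sup_{B_{2r}(x)}|\psi_{\kappa r}*b|\le\kappa\ \text{ for all }r\ge R\Big\}.
\]
This field is stationary. By the ergodic theorem, almost surely $b(r\,\cdot)\to0$ weakly-$*$ in $L^\infty$ as $r\to\infty$. The translates of $\psi_\kappa$ by vectors in a bounded set form a precompact subset of $L^1$. Hence $\sup_{B_{Mr}}|\psi_{\kappa r}*b|\to0$ for every $M$. If $|x|\le R$ and $r\ge\sigma R$, then $B_{2r}(x)\subseteq B_{(2+1/\sigma)r}$. So, for each $\sigma>0$, we have $\sup_{B_R}r_*\le\sigma R$ when $R$ is large. We let $\Om_0$ be the event on which \eqref{e.sublin} holds; it is invariant and has full probability.

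\medskip
{\itshape Step 3: Averages of the gradient.} Fix $x$ and $r\ge1$. Let $\zeta$ be a standard cutoff function that equals $1$ on $B_r(x)$ and is supported in $B_{2r}(x)$, and let $c$ be the mean of $w$ over $B_{2r}(x)$. By \eqref{e.wsub},
\begin{equation}\label{e.test}
\Lambda^{-1}\int\zeta|Dw|\le K\int\zeta+\int b\cdot F-\int ADw\cdot D\zeta,\qquad F:=(w-c)D\zeta.
\end{equation}
Integrating the last term by parts and using the linear growth of $w$, we first see that
\[
S:=\sup_{r\ge r_*(x)}\fint_{B_r(x)}|Dw|<\infty.
\]
Now let $r\ge r_*(x)$. By Poincar\'e's inequality, $\|F\|_{L^1}+r\|DF\|_{L^1}\le CSr^n$. Therefore
\[
\int b\cdot F=\int(\psi_{\kappa r}*b)\cdot F+\int b\cdot(F-\psi_{\kappa r}*F)\le C\kappa Sr^n.
\]
The last term in \eqref{e.test} is at most $CSr^{n-1}\le C\kappa Sr^n$. It follows that $S\le CK+C\kappa S$. We fix $\kappa$ with $C\kappa\le1/2$ and obtain $S\le CK$.

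Given $x'\in\R^n$, use \eqref{e.mviw} with $R=2|x'-x|+r_*(x)$ and with $c$ the mean of $w$ over $B_R(x)$. Poincar\'e's inequality and the bound on $S$ give
\[
w(x')\le\sup_{B_{r_0}(x)}w+CK\big(|x'-x|+r_*(x)\big).
\]
This proves (i) for a suitable $L=L(n,\Lambda)$.

\medskip
{\itshape Step 4: The unit scale.} Under the hypotheses of (ii), the function $h=\widehat w(x)+5r_0L_\mu-w$ is nonnegative in $B_{5r_0}(x)$. There it solves a linear equation $-\Div(ADh)+\tilde b\cdot Dh=\tilde f$ with $|\tilde b|\le\Lambda$ and $|\tilde f|\le K$. Harnack's inequality \cite[Theorems 8.17 and 8.18]{GT} states that
\[
\sup_{B_{r_0}(x)}h\le C\Big(\inf_{B_{r_0}(x)}h+K\Big).
\]
By (i), the infimum is at most $L_\mu(r_*(x)+5r_0)$. Hence $\widehat w(x)-w(x)\le h(x)\le CL_\mu r_*(x)$.
\end{proof}

\subsection{The large scale average of $m_\mu$}
It is immediate from \eqref{e.m} that $m_\mu$ is $L_\mu$-Lipschitz in each variable, vanishes on the diagonal, and satisfies
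\begin{equation}\label{e.subadd}
m_\mu(x+x',y+x',\om)=m_\mu(x,y,\tau_{x'}\om),\qquad m_\mu(x,y)\le m_\mu(x,x')+m_\mu(x',y).
\end{equation}
To move the vertex $y$ we use, as in \cite{AS2,JST}, a combination of Egorov's argument and the ergodic theorem. We state it separately because it is needed twice.

\begin{lemma}\label{l.egorov}
Let $(X_\rho)_{\rho\ge1}$ be nonnegative random variables, continuous in $\rho$, that tend to $0$ almost surely as $\rho\to\infty$. Then, almost surely, for all $R,\sigma>0$,
\[
\lim_{\rho\to\infty}\ \sup_{y\in B_R}\ \inf_{y'\in B_\sigma(y)}X_\rho(\tau_{\rho y'}\om)=0.
\]
\end{lemma}

\begin{proof}
For $j,k\in\N$, let $E_{j,k}=\{\sup_{\rho\ge j}X_\rho>1/k\}$. Take $\om$ such that, for all $j$ and $k$, the set $\{x:\tau_x\om\in E_{j,k}\}$ has asymptotic density $\bP(E_{j,k})$. Given $R$, $\sigma$ and $k$, choose $j$ with $\bP(E_{j,k})<(\sigma/(R+\sigma))^n$. For large $\rho$, the set of $y'\in B_{R+\sigma}$ with $\tau_{\rho y'}\om\in E_{j,k}$ has measure less than $|B_\sigma|$. Each ball $B_\sigma(y)$ with $y\in B_R$ then contains a point $y'$ with $X_\rho(\tau_{\rho y'}\om)\le1/k$.
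\end{proof}

\begin{proof}[Proof of Theorem \ref{t.shape}]
Fix $\mu\in\mathcal M$. For $x\in\Q^n$, \eqref{e.subadd} and the Lipschitz bound allow us to apply Kingman's subadditive ergodic theorem. Thus $\rho^{-1}m_\mu(\rho x,0)$ converges almost surely, along integers and hence along real $\rho$. Since $|m_\mu(\rho x+y,y)-m_\mu(\rho x,0)|\le2L_\mu|y|$, the limit is translation invariant, and so it is a constant $\ol m_\mu(x)$. By the Lipschitz bound again, $\ol m_\mu$ extends to an $L_\mu$-Lipschitz function on $\R^n$, and for each $R\in\N$,
\[
X_\rho:=\sup_{|x|\le2R+1}\big|\rho^{-1}m_\mu(\rho x,0)-\ol m_\mu(x)\big|\to0\quad\text{almost surely}.
\]
In particular $\ol m_\mu$ is positively homogeneous. For $x,y\in B_R$ and $|y'-y|<\sigma\le1$,
\[
\big|\rho^{-1}m_\mu(\rho x,\rho y,\om)-\ol m_\mu(x-y)\big|\le X_\rho(\tau_{\rho y'}\om)+2L_\mu\sigma.
\]
Lemma \ref{l.egorov} now gives \eqref{e.shape}, and we intersect the events over $R\in\N$ and $\mu\in\mathcal M$. By \eqref{e.shape} and \eqref{e.subadd}, $\ol m_\mu$ is subadditive, and hence convex.

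Finally, let $\mu'<\mu$. Then $\cS_{\mu'}\subseteq\cS_\mu$. By Theorem \ref{t.reg}(i), the two envelopes of any $w\in\cS_{\mu'}$ differ at $x$ from $\sup_{B_{r_0}(x)}w$ by at most $L_{\mu'}r_*(x)$ and $L_\mu r_*(x)$, respectively. So $m_{\mu'}(x,y)\le m_\mu(x,y)+(L_{\mu'}+L_\mu)(r_*(x)+r_*(y))$, and \eqref{e.sublin} gives $\ol m_{\mu'}\le\ol m_\mu$.
\end{proof}

The metric need not solve the equation, but away from its vertex it is close to a solution.

\begin{lemma}\label{l.lift}
Let $\om\in\Om_0$, $\mu\in\mathcal M$, $R>0$ and $|y|\ge R+6r_0$. There is a $C^2$ solution $w$ of $\cN[w]=\mu$ in $B_{R+5r_0}$ such that
\[
|w(x)-m_\mu(x,y)|\le CL_\mu\big(r_*(x)+r_*(y)\big)\quad\text{for }|x|\le R.
\]
\end{lemma}

\begin{proof}
Cover $\ol B_R$ by finitely many balls $B_1(x_j)$. Choose $w_j\in\cS_\mu$ with $\widehat w_j(y)=0$ and $\widehat w_j(x_j)\ge m_\mu(x_j,y)-1$. By (F1), $u=\max_jw_j$ belongs to $\cS_\mu$. Since $\widehat u=\max_j\widehat w_j$, we have $\widehat u(y)=0$ and $\widehat u\ge m_\mu(\cdot,y)-3L_\mu$ on $\ol B_R$.

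Let $w\in\cS_\mu$ be the lift of $u$ in $B_{R+5r_0}$. On $B_{r_0}(y)$ we have $w=u\le L_\mu r_0$, so Theorem \ref{t.reg}(i) gives $\widehat w(y)\le2L_\mu r_*(y)$. Using $w\ge u$ and \eqref{e.m}, we find
\[
m_\mu(x,y)-3L_\mu\le\widehat w(x)\le m_\mu(x,y)+2L_\mu r_*(y)\quad\text{for }|x|\le R.
\]
Theorem \ref{t.reg}(ii) allows us to replace $\widehat w(x)$ by $w(x)$.
\end{proof}

\section{The proofs of Theorems \ref{t.cell} and \ref{t.hom}}\label{s.cell}

We write
\[
H^\del(p):=-\del v^\del(0;p),\qquad w^\del(x):=p\cdot x+v^\del(x;p)-v^\del(0;p).
\]
By (F2), the functions $H^\del$ are convex, uniformly Lipschitz and locally uniformly bounded.

\begin{lemma}\label{l.compact}
Let $\om\in\Om_0$ and $p\in\R^n$. For all $x,y\in\R^n$ and $\del\in(0,1]$,
\begin{equation}\label{e.vreg}
|v^\del(x;p)-v^\del(y;p)|\le C_p\big(|x-y|+r_*(x)+r_*(y)\big).
\end{equation}
If $\del_j\to0$ and $H^{\del_j}(p)\to\mu$, then a subsequence of $w^{\del_j}$ converges in $C^2_{\rm loc}(\R^n)$ to some $w\in\cS_\mu(\om)$ with $\cN[w]=\mu$.
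\end{lemma}

\begin{proof}
The function $w^\del$ has linear growth and $|\cN[w^\del]|=|\del v^\del|\le C_p$. So \eqref{e.vreg} follows from Theorem \ref{t.reg}(ii) and the Lipschitz continuity of the envelope. By \eqref{e.sublin}, $|w^\del(x)|/(1+|x|)$ is then bounded uniformly in $x$ and $\del$. Since $\cN[w^\del]=H^\del(p)-\del(w^\del-p\cdot x)$, the second claim follows from the interior estimates.
\end{proof}

Steps 1 and 2 below are the reversed perturbed test function argument of \cite{AS1,AT}. As in \cite{JST}, it uses no gradient bound.

\begin{proof}[Proof of Theorem \ref{t.cell}]
In Steps 1--3 we fix $\om\in\Om_1$ and show that $H^\del(p)\to\ol H(p)$ for all $p$.

\medskip
{\itshape Step 1: Comparison with a solution.} Fix $p\in\R^n$, $\mu\in\mathcal M$ and $\sigma\in(0,1)$. Let $M$ be a bound for $|\del v^\del(\cdot;p)|+|\mu|$, independent of $\del$, and put $R=1+M/\sigma$. Suppose that $w$ is a $C^2$ solution of $\cN[w]=\mu$ near $\ol B_{R/\del}$, and set $\phi(x)=w(x)-w(0)-p\cdot x$. We claim that, with $C_1=C_1(n,\Lambda)\ge1$,
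\begin{align}
\del\phi\le\sigma\ \text{ on }\ol B_{R/\del}\quad&\text{implies}\quad H^\del(p)\le\mu+C_1\sigma,\label{e.a}\\
\del\phi\ge-\sigma\ \text{ on }\ol B_{R/\del}\quad&\text{implies}\quad H^\del(p)\ge\mu-C_1\sigma.\label{e.b}
\end{align}
Let $\chi(x)=(1+|x|^2)^{1/2}-1$. Its first two derivatives are bounded, and $\del\sigma\chi\ge M$ on $\partial B_{R/\del}$. In the first case, \eqref{e.pert} shows that
\[
\phi-\sigma\chi-\del^{-1}(\mu+C_1\sigma)
\]
is a subsolution of \eqref{e.cell} in $B_{R/\del}$ if $C_1$ is large, and it lies below $v^\del$ on the boundary. Comparing the two functions at the origin gives \eqref{e.a}. For \eqref{e.b}, use the supersolution $\phi+\sigma\chi-\del^{-1}(\mu-C_1\sigma)$ in the same way.

Now let $|\xi|=1$ and $\lambda>R+1$. For small $\del$, we take as $w$ the solution given by Lemma \ref{l.lift} for the radius $R/\del$ and the vertex $y=-\lambda\xi/\del$. By \eqref{e.sublin} and Theorem \ref{t.shape},
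\begin{equation}\label{e.philim}
\del\phi(x/\del)\to\ol m_\mu(x+\lambda\xi)-\ol m_\mu(\lambda\xi)-p\cdot x\quad\text{as }\del\to0,\text{ uniformly for }|x|\le R.
\end{equation}

\medskip
{\itshape Step 2: Bounds on $\cK_\mu$ and on its boundary.} We show that
\begin{equation}\label{e.bounds}
\limsup_{\del\to0}H^\del(p)\le\mu\ \text{ for }p\in\cK_\mu,\qquad\liminf_{\del\to0}H^\del(p)\ge\mu\ \text{ for }p\in\partial\cK_\mu.
\end{equation}
Suppose first that $\ol m_\mu$ is differentiable at the unit vector $\xi$ and that $p=D\ol m_\mu(\xi)$. By homogeneity, the limit in \eqref{e.philim} equals $\lambda\,o(|x|/\lambda)$, and so it is less than $\sigma/2$ on $\ol B_R$ if $\lambda$ is large. Since $\sigma$ is arbitrary, \eqref{e.a} gives the first bound for this $p$.

The set of $p$ for which the first bound holds is closed and convex. It therefore contains the closed convex hull of these gradients. The hull is contained in $\cK_\mu$. Its support function is at least $D\ol m_\mu(x)\cdot x=\ol m_\mu(x)$ at every nonzero point of differentiability, and such points are dense. Hence the hull is all of $\cK_\mu$.

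If $p\in\partial\cK_\mu$, a supporting hyperplane provides a unit vector $\xi$ with $p\cdot\xi=\ol m_\mu(\xi)$. Since $\ol m_\mu(x+\lambda\xi)\ge p\cdot(x+\lambda\xi)$, the limit in \eqref{e.philim} is nonnegative. The second bound now follows from \eqref{e.b}.

\medskip
{\itshape Step 3: Convergence at the origin.} By \eqref{e.Hbar} and \eqref{e.bounds}, $\limsup H^\del(p)\le\ol H(p)$. By Lemma \ref{l.compact} and the definition of $\mu_*$, $\liminf H^\del(p)\ge\mu_*$. This settles the case $\ol H(p)=\mu_*$.

Otherwise, take rational numbers with $\mu_*<\mu'<\mu<\ol H(p)$, and a point $p_0\in\cK_{\mu'}\subseteq\cK_\mu$. Since $p\notin\cK_\mu$, there is $t\in[0,1)$ with $p_t:=(1-t)p_0+tp\in\partial\cK_\mu$. By \eqref{e.bounds} and convexity,
\[
\mu\le\liminf_{\del\to0}H^\del(p_t)\le(1-t)\mu'+t\liminf_{\del\to0}H^\del(p).
\]
This forces $t>0$ and $\liminf H^\del(p)\ge\mu$. Letting $\mu\uparrow\ol H(p)$, we conclude that $H^\del(p)\to\ol H(p)$. The argument allows infinite values of $\ol H(p)$, but (F2) now shows that $\ol H$ is finite, convex and Lipschitz.

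\medskip
{\itshape Step 4: Convergence on balls of radius $R/\del$.} For each $p\in\Q^n$, apply Lemma \ref{l.egorov} to $X_\rho=|H^{1/\rho}(p)-\ol H(p)|$. Let $\widetilde\Om$ be the intersection of the resulting events with $\Om_1$. For $y\in B_R$ and $|y'-y|<\sigma\le1$, stationarity and \eqref{e.vreg} give
\[
\big|\del v^\del(y/\del,\om;p)+\ol H(p)\big|\le X_{1/\del}(\tau_{y'/\del}\om)+C_p\Big(\sigma+2\del\sup_{B_{(R+1)/\del}}r_*\Big).
\]
Take the infimum over $y'$ and the supremum over $y$, and let $\del\to0$ and then $\sigma\to0$. This proves \eqref{e.celllim} for rational $p$. The Lipschitz dependence on $p$ in (F2) extends it to all $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.hom}]
The properties of $\ol H$ were obtained above. For the convergence we use the perturbed test function method of Evans \cite{Ev}. Fix $\om\in\widetilde\Om$. For each $\sigma>0$, the datum $u_0$ is within $\sigma$ of a smooth function with bounded first and second derivatives. By \eqref{e.pert} and comparison, $|u^\ep(x,t)-u_0(x)|\le2\sigma+C_\sigma t$, with $C_\sigma$ independent of $\ep\le1$. Hence the upper and lower half-relaxed limits $u^*$ and $u_*$ of $u^\ep$ obey the same bound, and they equal $u_0$ at $t=0$.

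Let $\varphi$ be smooth, let $u^*-\varphi$ have a strict local maximum at $(x_0,t_0)$ with $t_0>0$, and put $p=D\varphi(x_0,t_0)$. By Theorem \ref{t.cell}, $\ep v^\ep(x/\ep;p)\to-\ol H(p)$ locally uniformly. So, along a sequence $\ep\to0$, the function $u^\ep-\varphi-\ep v^\ep(\cdot/\ep;p)$ has local maxima at points $(x_\ep,t_\ep)\to(x_0,t_0)$. Since $v^\ep$ is $C^2$, we may use $\varphi+\ep v^\ep(\cdot/\ep;p)$ as a test function in \eqref{e.gen}. By \eqref{e.cell} and \eqref{e.pert},
\[
\varphi_t(x_\ep,t_\ep)-\ep v^\ep(x_\ep/\ep;p)\le C\big(|D\varphi(x_\ep,t_\ep)-p|+\ep|D^2\varphi(x_\ep,t_\ep)|\big).
\]
In the limit, $\varphi_t(x_0,t_0)+\ol H(p)\le0$. Thus $u^*$ is a subsolution of \eqref{e.hom}, and in the same way $u_*$ is a supersolution. Comparison gives $u^*\le\ol u\le u_*$, which is the asserted convergence.
\end{proof}

\section{A formula for the effective Hamiltonian, and enhancement}\label{s.formula}

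Since $v^\del$ is stationary with bounded derivatives, the fields $Dv^\del$, $\Div(A(p+Dv^\del))$ and $b\cdot Dv^\del=\Div(v^\del b)$ have mean zero. We take expectations in \eqref{e.cell} and use Theorem \ref{t.cell}, bounded convergence, (A4) and Jensen's inequality. This gives
\begin{equation}\label{e.formula}
\ol H(p)=\lim_{\del\to0}\E\big[H(p+Dv^\del(0,\cdot\,;p),0,\cdot)\big]\ge\Lambda^{-1}|p|-\Lambda.
\end{equation}
In particular, $\ol H$ is coercive although $H$ need not be.

For the G-equation we can say exactly when the flow increases the speed. The criterion is the one found in \cite{CNS,CS} for $d=0$, so viscosity never removes the enhancement altogether.

\begin{theorem}\label{t.enh}
Let $d$ and $V$ be as in \eqref{e.G}. Then $\ol H$ is positively homogeneous of degree one, and
\begin{equation}\label{e.enh}
\ol H(p)=\E V\cdot p+\lim_{\del\to0}\E\big|p+Dv^\del(0,\cdot\,;p)\big|\ge\E V\cdot p+|p|.
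\end{equation}
Equality holds if and only if, almost surely, $(V(x,\om)-\E V)\cdot p=0$ for all $x\in\R^n$.
\end{theorem}

\begin{proof}
By uniqueness, $v^\del(\cdot;\lambda p)=\lambda v^\del(\cdot;p)$ for $\lambda\ge0$, which gives the homogeneity. Since $\E[V\cdot Dv^\del]=0$, \eqref{e.enh} follows from \eqref{e.formula} and Jensen's inequality. If $V\cdot p$ is constant, then so is $v^\del$, and equality holds.

Conversely, suppose that equality holds for some $p\ne0$, and let $\xi=p/|p|$. Then $\ol H(p)>0$, because $|\E V|<1$. The field $|Dw^\del|-\xi\cdot Dw^\del$ is stationary and nonnegative, and its mean $\E|p+Dv^\del|-|p|$ tends to zero. So, along a sequence $\del_j\to0$, it tends to zero in $L^1_{\rm loc}(\R^n)$ almost surely. Fix such an $\om\in\widetilde\Om$. Lemma \ref{l.compact} provides an entire $C^2$ solution of $\cN[w]=\ol H(p)$ with $Dw=|Dw|\xi$. Thus $w(x)=g(\xi\cdot x)$ with $g'\ge0$, and
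\[
-d\,g''(\xi\cdot x)+\big(1+V(x)\cdot\xi\big)g'(\xi\cdot x)=\ol H(p)>0.
\]
At a zero of $g'$ we would also have $g''=0$, which is impossible. Hence $g'>0$, and the equation shows that $V\cdot\xi$ depends only on $\xi\cdot x$. Apply the divergence theorem in a cylinder with axis $\xi$, fixed height and radius $R$, and let $R\to\infty$. Since $V$ is bounded, the flux through the lateral surface is negligible compared with the area of the bases. Therefore $V\cdot\xi$ is constant, and by the ergodic theorem it equals $\E V\cdot\xi$ almost surely.
\end{proof}

\end{document}
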